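\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newtheorem{maintheorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{question}[lemma]{Question}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\cL}{\mathcal L}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cB}{\mathcal B}
\newcommand{\eps}{\varepsilon}
\newcommand{\tmix}{t_{\mathrm{mix}}}
\newcommand{\gap}{\mathtt{gap}}
\DeclareMathOperator{\var}{Var}
\DeclareMathOperator{\Cov}{Cov}

\begin{document}
\title{Critical Ising model above four dimensions exhibits cutoff}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Glauber dynamics for the Ising model on $\Z^d$ has cutoff throughout the high-temperature phase. At the critical temperature, polynomial bounds on the mixing time are known for $d=2$ and $d\ge5$, while on the complete graph the cutoff is known to disappear.

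We determine the asymptotics of the critical mixing time in every dimension $d\geq5$. On a box of side $L$ with free boundary, the dynamics has cutoff at time $\frac{d-4}{2}\,\gap^{-1}\log L$, which is of order $L^2\log L$. The inverse gap is asymptotic to a constant times the top eigenvalue of the spin covariance matrix. We also show that the inverse log-Sobolev constant is $O(L^2)$ under any boundary condition. The proofs rest on a one-sided tree diagram bound that holds in an arbitrary external field.
\end{abstract}
\maketitle

\section{Introduction}

The ferromagnetic \emph{Ising model} on a finite graph, with couplings $J_{xy}\ge0$ and a real external field $g$, is the measure
\[
\mu(\sigma)\propto\exp\Big(\sum_{xy}J_{xy}\sigma_x\sigma_y+\sum_xg_x\sigma_x\Big)
\]
on configurations of $\pm1$ spins. In its heat-bath \emph{Glauber dynamics}, each spin is resampled at rate one from its conditional law given the others. Let $\gap$ be the spectral gap of the generator, and let $\tmix(\eps)$ be the first time at which the worst-case total-variation distance from $\mu$ is at most $\eps$. A sequence of chains has \emph{cutoff} if $\tmix(\eps)/\tmix(1-\eps)\to1$ for all $0<\eps<1$.

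Our subject is the box $\Lambda_L=\{1,\dots,L\}^d$ with all couplings equal to the critical value $\beta_c$. The \emph{critical slowdown} conjecture says that the dynamics then relaxes in time polynomial in $L$. Ding, Lubetzky and Peres \cite{DLP} proved its analogue on regular trees. They also found that on the critical tree $\tmix$ exceeds $\gap^{-1}$ by at least a logarithm of the volume, and they asked for the exact order of both. On the lattice, polynomial bounds were later proved for $d=2$ \cite{LS1} and for $d\ge5$ \cite{BD}.

We answer the lattice version of their question in all dimensions above four, including the leading constant. Let $\chi_L$ be the largest eigenvalue of the matrix $(\mu(\sigma_x\sigma_y))_{x,y\in\Lambda_L}$.

\begin{maintheorem}\label{thm-cutoff}
Fix $d\ge5$. The Glauber dynamics for the critical Ising model on $\Lambda_L$, with free boundary and no field, has cutoff: for every $0<\eps<1$,
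\[
\tmix(\eps)=\Big(\frac{d-4}{2}+o(1)\Big)\,\gap^{-1}\log L .
\]
Moreover, there is a constant $D=D(d)\in(0,1]$ such that $\gap=(D+o(1))/\chi_L\asymp L^{-2}$.
\end{maintheorem}

To our knowledge, this is the first proof of cutoff for the Ising model at its critical point. The constant has a simple meaning. Starting from all-plus, nonlinear effects bring the magnetization down to about $1/L$ in time of order $L^2$. From then on it decays at rate $\gap$, until it is lost in the equilibrium fluctuations, which have size $L^{-(d-2)/2}$. The ratio of the two levels is $L^{(d-4)/2}$.

Up to constants, the upper bound holds under any boundary condition. Let $\alpha$ denote the log-Sobolev constant.

\begin{maintheorem}\label{thm-lsi}
Fix $d\ge5$. For the critical Ising model on any subset of $\Lambda_L$, with each boundary site plus, minus or free, $\alpha^{-1}=O(L^2)$. Hence $\tmix(1/4)=O(L^2\log L)$.
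\end{maintheorem}

Our proofs pass through Ising models with fields of both signs, where the classical bounds on cumulants are unavailable. The following theorem replaces them. Let $U_{xyz}$ be the third joint cumulant of $\sigma_x,\sigma_y,\sigma_z$, and write $U(x,w,h)=\sum_{y,z}U_{xyz}w_yh_z$.

\begin{maintheorem}\label{thm-tree}
Consider a ferromagnetic Ising model on any finite graph in any real field. Let $G$ be the two-point function of the same model at zero field. Then
\begin{equation}\label{eq-crude}
|U_{xyz}|\le2\sum_vG_{xv}G_{vy}G_{vz}.
\end{equation}
For $h\ge0$ put $T_x(h)=\sum_vG_{xv}(Gh)_v^3$. The joint cumulant of $\sigma_x$ and three copies of $h\cdot\sigma$ is at least $-2T_x(h)$, and
\begin{equation}\label{eq-fine}
U(x,h,h)^2\le4\,(Gh)_x\,T_x(h).
\end{equation}
\end{maintheorem}

At zero field, the bound on the fourth cumulant is Aizenman's tree diagram bound \cite{A}.

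\subsection{Background}
On the complete graph the dynamics has cutoff at high temperature and has none at criticality \cite{LLP,DLP2}. On $\Z^d$, Lubetzky and Sly proved cutoff for all $\beta<\beta_c$ \cite{LS2,LS3}. The closest result to ours is that of Bauerschmidt and Dagallier \cite{BD}. Using the correlation inequality of Ding, Song and Sun \cite{DSS}, they showed that $\alpha^{-1}\le L^{C}$ at $\beta_c$ for $d\ge5$, with an exponent that depends on the amplitude of the susceptibility.

\subsection{Techniques and proof ideas}
We use Eldan's stochastic localization \cite{E,CE}, viewed as a noisy observation of the spins \cite{EM}. It is closely related to the Polchinski flow of \cite{BD}. After time $t$ the posterior is an Ising model at $\beta_c-t$ in a random field. As in \cite{BD}, the inequality of \cite{DSS} bounds its covariance by $C/t$. As in \cite{E}, the fluctuations of the covariance are driven by third cumulants. Theorem~\ref{thm-tree} shows that these are small, which lets us replace $C$ by $1+o(1)$ and gives Theorem~\ref{thm-lsi}. Theorem~\ref{thm-tree} itself comes from following the Schwarzian derivative through Weitz's recursion \cite{W}.

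For Theorem~\ref{thm-cutoff} we follow the projection $Z$ of the configuration on finitely many eigenvectors of the covariance matrix. Using a corrector in the spirit of Kipnis and Varadhan \cite{KV}, we show that the drift of $Z$ is linear, up to an error controlled by the entropy production. We then show that any entropy not explained by $Z$ is dissipated much faster than $Z$ decays. Together these facts can be iterated over order $\log L$ periods of length $L^2$.

\subsection{Organization}
Section~\ref{sec-prelim} collects the tools we use. Sections~\ref{sec-tree} and~\ref{sec-lsi} prove Theorems~\ref{thm-tree} and~\ref{thm-lsi}. Section~\ref{sec-modes} studies $Z$, and Section~\ref{sec-cutoff} proves Theorem~\ref{thm-cutoff}. Open problems are in Section~\ref{sec-open}.

\section{Preliminaries}\label{sec-prelim}

Throughout, $d\ge5$, $\beta=\beta_c$ and $n=L^d$. We write $\|\cdot\|$ for the $\ell^2$ norm and its operator norm. Constants $c,C$ and those implicit in $\lesssim$ never depend on $L$.

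\subsection{Entropy and Dirichlet form}
Let $\nabla_xf$ be half the difference between the values of $f$ at $\sigma_x=1$ and at $\sigma_x=-1$. Let $p_x$ be the mean of $\sigma_x$ given the other spins, and $c_x=1-p_x^2$. The generator is $\cL f=-\sum_x(\sigma_x-p_x)\nabla_xf$, with semigroup $P_t$ and Dirichlet form
\[
\cE(f,f')=\sum_x\mu(c_x\nabla_xf\,\nabla_xf').
\]
For a law $\nu$ with density $\varphi$ with respect to $\mu$, put $H(\nu)=H(\nu|\mu)=\nu(\log\varphi)$ and $I(\nu)=\cE(\sqrt\varphi,\sqrt\varphi)$. Then $\alpha=\inf I/H$, and $\frac{d}{dt}H\le-4I$ along the dynamics \cite{DS}. By the Herbst argument and \cite{BG}, any $\sigma\sim\nu$ can be coupled with $\sigma'\sim\mu$ so that
\begin{equation}\label{eq-hamming}
\E\|\sigma-\sigma'\|_1\lesssim\sqrt{nH(\nu)/\alpha}.
\end{equation}
If $\P'$ is a law on paths with marginals $\nu'_t$, and $\P_\mu$ is the law of the stationary chain, then
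\begin{equation}\label{eq-dv}
\int_0^TI(\nu'_t)\,dt\le H(\P'|\P_\mu).
\end{equation}
This is the Donsker--Varadhan bound. It follows from the entropy inequality and the Feynman--Kac formula with potential $-\cL\sqrt{\varphi'_t}/\sqrt{\varphi'_t}$, where $\varphi'_t=d\nu'_t/d\mu$.

\subsection{Static estimates}
We use the following known results.
\begin{itemize}
\item[(S1)] \cite{DSS} In any ferromagnet and any field,
\[
0\le\tfrac12\big[\mu(\sigma_y\mid\sigma_x=1)-\mu(\sigma_y\mid\sigma_x=-1)\big]\le G_{xy},
\]
where $G$ is the zero-field two-point function.
\item[(S2)] \cite{A,DP} On $\Z^d$, $\langle\sigma_0\sigma_x\rangle_{\beta-t}\le C(1+|x|)^{2-d}e^{-c\sqrt t|x|}$ for $0\le t\le\beta$. Also, the Fourier transform of the critical two-point function is at most $C|p|^{-2}$ \cite{FSS}.
\item[(S3)] $\chi_L\ge cL^2$. This is proved in \cite{CJN} assuming $\langle\sigma_0\sigma_x\rangle_{\beta}\asymp|x|^{2-d}$, which holds by \cite{DP}.
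\item[(S4)] \cite{EGPS} The critical magnetization at the center of $[-\ell,\ell]^d$ with plus boundary is at most $C/\ell$. In particular the critical Gibbs measure $\mu^\infty$ on $\Z^d$ is unique.
\end{itemize}

Let $k=k_\xi$ denote the kernel $C(1+|x|)^{2-d}e^{-c|x|/\xi}$, and also convolution with it. An Ising model on a finite subgraph of $\Z^d$, in any field, has \emph{range} $\xi\ge1$ if its zero-field two-point function is at most $k_\xi$. By (S2) and Griffiths' inequality, with suitable constants in $k$, a model inside $\Lambda_L$ with couplings at most $\beta-t$ has range
\[
\xi_t=\min(L,t^{-1/2}).
\]
In a model of range $\xi$, (S1) shows that the covariance matrix satisfies $0\le\Sigma\le k$ entrywise, so $\|\Sigma\|\lesssim\xi^2$. Since this holds in every field, $f\cdot\sigma$ is subgaussian with variance proxy $\langle|f|,k|f|\rangle$. Thus, for any $\nu$ and $u=\nu(\sigma)-\mu(\sigma)$,
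\begin{equation}\label{eq-transport}
\langle f,u\rangle^2\le2H(\nu)\langle|f|,k|f|\rangle,\qquad\|u\|^2\lesssim\xi^2H(\nu).
\end{equation}

\subsection{Stochastic localization}
For an edge $e=xy$ put $(\partial f)_e=f_x+f_y$, and let $Q=\partial^{T}\partial$. For $t\le\beta$ we observe
\[
Y(t)=t\,\partial\sigma+B(t),
\]
where $B$ is a standard Brownian motion indexed by the edges. After time $\beta$ we observe single sites in the same way, and $\partial$ then denotes the identity. Let $\cF_t$ be the filtration of the observations. We write $\E_\nu$ for expectation when $\sigma\sim\nu$, and $\nu_t$ for the posterior.

For $t\le\beta$, the posterior $\mu_t$ is the Ising model with couplings $\beta-t$ and additional field $\partial^TY(t)$. For $t\ge\beta$ it is a product measure. Let $m_t$ and $\Sigma_t$ be its mean and covariance matrix, let $\Cov_t$ denote covariance under it, and set
\[
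u_t=\nu_t(\sigma)-m_t,\qquad H_t=H(\nu_t|\mu_t).
\]
The following standard identities come from It\^o's formula and Girsanov's theorem (see \cite{CE,EM}). Under $\E_\nu$, up to martingale terms,
\begin{equation}\label{eq-du}
d\mu_t(f)=\langle\partial\Cov_t(f,\sigma),\partial u_t\rangle\,dt,\qquad du_t=-\Sigma_tQu_t\,dt.
\end{equation}
Under $\E_\mu$, the vector $\Cov_t(f,\sigma)$ obeys the second of these equations, and for a Brownian motion $W$,
\begin{equation}\label{eq-riccati}
d\Sigma_t=-\Sigma_tQ\Sigma_t\,dt+d\mathcal M_t,\qquad d\mathcal M_t=U(\cdot,\cdot,\partial^TdW).
\end{equation}
Finally,
\begin{equation}\label{eq-decomp}
\E_\nu H_s=\tfrac12\int_s^\infty\E_\nu\|\partial u_t\|^2dt,\qquad
\E_\mu\var_{\mu_s}f=\int_s^\infty\E_\mu\|\partial\Cov_t(f,\sigma)\|^2dt .
\end{equation}

\subsection{Local averages}\label{sub-local}
Let $\mu$ be the free measure on $\Lambda_L$, and fix $t,\tau>0$. By finite speed of propagation \cite{Li}, $\|\nabla_xP_\tau\sigma_y\|_\infty\le C_\tau e^{-|x-y|}$, and far from the boundary $P_\tau\sigma_y$ is uniformly close to its infinite-volume version. By FKG and (S1),
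\[
|\Cov_t(f,\sigma_x)|\le\sum_y\|\nabla_yf\|_\infty\, k(x-y),
\]
where $k$ is summable uniformly in $L$. Also by (S1), the influence of distant fields on $\mu_t(f)$, for local $f$, is uniformly small.

Thus functions $f_x$ such as $\sum_y\nabla_xP_\tau\sigma_y$ or $\sum_y\Cov_t(\cL P_\tau\sigma_y,\sigma_x)$, their products, and their $\mu_t$-expectations, are bounded. Away from the boundary they are uniformly approximable by translates of one local function of $(\sigma,B)$. Suppose that $\nu$ can be coupled to $\mu$ with $o(n)$ expected disagreements, and that $b$ is a unit vector with $\|b\|_\infty\lesssim n^{-1/2}$. Then
\begin{equation}\label{eq-local}
\sum_xb_x^2\,\E_\nu f_x\longrightarrow\E_{\mu^\infty}f_0\qquad(L\to\infty),
\end{equation}
where $f_0$ is the infinite-volume version. By truncation, $f_x$ may also contain local factors that grow exponentially in $B(t)$.

\section{Cumulants in an arbitrary field}\label{sec-tree}

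\begin{proof}[Proof of Theorem~\ref{thm-tree}]
Write $\mu(\sigma_x)=\tanh\phi_x$. Let $y_1,y_2,\dots$ be the neighbors of $x$, with couplings $J_1,J_2,\dots>0$. Form the $i$-th child system by deleting $x$ and adding to the field at $y_j$ the amount $J_j$ for $j<i$ and $-J_j$ for $j>i$. Let $\tanh\phi^{(i)}$ be its magnetization at $y_i$. Telescoping the ratio of partition functions gives Weitz's recursion
\[
\phi_x=g_x+\sum_iF_i(\phi^{(i)}),\qquad\tanh F_i(\phi)=\tanh J_i\,\tanh\phi .
\]
Unroll it into a finite tree. Each node $a$ carries a site $v(a)$, a function $\phi_a$ of $g$, and a map $F_a$. At the root we take $F_a=\tanh$. Let $\omega(a)>0$ be the product of $F'_{a'}(\phi_{a'})$ over the non-root nodes $a'$ on the path from the root to $a$. The chain rule, (S1) and Griffiths' inequality give
\begin{equation}\label{eq-weights}
\sum_{a:v(a)=v}\omega(a)=\frac{\partial\phi_x}{\partial g_v}\le G_{xv},\qquad0\le\frac{\partial\phi_a}{\partial g_y}\le G_{v(a)y}.
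\end{equation}
Differentiating twice,
\[
U_{xyz}=(1-\tanh^2\phi_x)\sum_a\omega(a)\frac{F_a''}{F_a'}(\phi_a)\,\frac{\partial\phi_a}{\partial g_y}\frac{\partial\phi_a}{\partial g_z}.
\]
Since $F_i'(\phi)=\sinh2J_i/(\cosh2J_i+\cosh2\phi)$, we have $|F_a''/F_a'|\le2$, and \eqref{eq-crude} follows.

For the rest we may assume $h>0$, by continuity. Replace $g$ by $g+sh$, and let primes denote $s$-derivatives, so that all $\phi_a'>0$. Put
\[
\mathcal S[\phi]=\phi'''-\tfrac32(\phi'')^2/\phi',
\]
which is $\phi'$ times the Schwarzian derivative of $\phi$. By Cauchy--Schwarz, $\mathcal S[\sum_i\phi_i]\ge\sum_i\mathcal S[\phi_i]$. The Schwarzian of $\tanh$ is $-2$, and therefore that of $F_i$ is $-2+2(F_i')^2$. So the composition rule gives
\[
\mathcal S[F_a\circ\phi]\ge F_a'(\phi)\big(\mathcal S[\phi]-2(\phi')^3\big).
\]
Let $m(s)=\tanh\phi_x$. Applying both rules down the tree, and then \eqref{eq-weights},
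\[
m'''\ge\mathcal S[m]\ge-2\sum_a\omega(a)(\phi_a')^3\ge-2T_x(h)\qquad\text{for all real }s.
\]
This is the bound on the fourth cumulant. Since $0\le m'\le(Gh)_x$, Taylor's formula gives $(Gh)_x\ge m''(0)s-T_x(h)s^2$ for all $s$. Optimizing over $s$ yields \eqref{eq-fine}.
\end{proof}

For a model of range $\xi$, define the norm
\[
[h]_x=(k|h|)_x+\Big(\xi^{-2}\sum_vk(x-v)(k|h|)_v^3\Big)^{1/3}.
\]
It satisfies $[h]_x\lesssim\|k|h|\|_\infty\lesssim\xi^2\|h\|_\infty$.

\begin{lemma}\label{lem-U}
In a model of range $\xi$:
\begin{itemize}
\item[(a)] $|U(x,w,h)|\lesssim\xi\,[w]_x[h]_x$. In particular, adding $h$ to the field changes $\Sigma$ by $O(\xi^3\|k|h|\|_\infty)$ as an operator on $\ell^\infty$, and hence on $\ell^2$.
\item[(b)] $\|U(x,w,\cdot)\|\lesssim\xi^{2.9}\|w\|_\infty$.
\item[(c)] If there are $O(\xi^d)$ sites, then $\sum_x\|U(x,w,\cdot)\|^2\lesssim\xi^{5.8}\|w\|^2$.
\end{itemize}
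\end{lemma}

\begin{proof}
By \eqref{eq-fine}, $|U(x,h,h)|\le2\xi[h]_x^2$ for $h\ge0$. Splitting into positive and negative parts and polarizing gives (a).

Put $f=k|w|$ and $r=\xi^{3/5}$. Since $(k*k)(y)\lesssim(1+|y|)^{4-d}$, we have $\sum_{|y|\le r}(k*k)(y)^2\lesssim r^3$. By \eqref{eq-crude} and Cauchy--Schwarz,
\[
U(x,w,\delta_z)^2\le4\,(k*k)(x-z)\sum_vk(x-v)k(v-z)f_v^2 .
\]
Summing over $|z-x|\le r$ gives at most $Cr^3\|f\|_\infty^2$. Summing also over $x$ gives at most $Cr^3\|f\|^2$. Both have the required size. For $d\ge7$ we may take $r=\infty$ here, because $\sum_y(k*k)(y)^2\lesssim\xi$. This proves (c) in that case.

For the remaining $z$ we use duality. Let $h$ be a unit vector supported at distance more than $r$ from $x$. Within distance $r/2$ of $x$ we have $k|h|\lesssim r^{-1/2}$, by Cauchy--Schwarz. Beyond that distance $k(x-v)\lesssim r^{-3}$, while Young's inequality gives $\|k|h|\|_3^3\le\|k\|_{6/5}^3\lesssim\xi^{7/2}$. Hence
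\[
[h]_x\lesssim r^{-1/2}+(\xi^{3/2}r^{-3})^{1/3}\lesssim\xi^{-0.1}.
\]
By (a), the far part of $U(x,w,\cdot)$ has norm $O(\xi^{0.9}[w]_x)$, which proves (b). For $d=5,6$ we have $\|k\|_{6/5}\lesssim\xi^{2-d/6}$, so H\"older's inequality gives
\[
\sum_x[w]_x^2\lesssim\|f\|^2+\xi^{d/3}\|f\|_3^2\lesssim\xi^4\|w\|^2 .
\]
This proves (c).
\end{proof}

\section{The log-Sobolev constant}\label{sec-lsi}

Let $A=\partial\Sigma\partial^T$ be the covariance matrix of the edge variables. We first show that Gaussian noise in the field bounds $A$ with the sharp constant, whatever the rest of the field may be.

\begin{lemma}\label{lem-noise}
There are $\eps,c>0$ such that the following holds whenever $t^{1+\eps}\le t_0<t\le\beta$. Take couplings $\beta-t$ and field $g+\partial^TB(t-t_0)$, with $g$ deterministic. Then for every deterministic $v$,
\[
\|\E A\|\le\frac1{t-t_0}+Ct^{-1+c},\qquad\big(\E\|(A-\E A)v\|^2\big)^{1/2}\le Ct^{-1+c}\|v\|.
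\]
\end{lemma}

\begin{proof}
We may assume that $t$ is small. All models below have range $\xi=t_0^{-1/2}$, and $1\le t\xi^2\le t^{-\eps}$.

By the Gaussian Poincar\'e inequality and Lemma~\ref{lem-U}(b), the map $v\mapsto(A-\E A)v$ has norm $O(\sqrt t\,\xi^{2.9})$ from $\ell^\infty$ to $\ell^\infty(L^2)$. Its norm from $\ell^1$ to $\ell^1(L^2)$ is $O(\xi^2)$, since $\Sigma\le k$. Riesz--Thorin interpolation gives the second claim.

\emph{Step 1: a sparse perturbation.} Let $q=\xi^{-17/4}$. Add to the field independent variables $\zeta_z$, equal to each of $1,2,3$ with probability $q$ and to $0$ otherwise. By \eqref{eq-crude}, this changes $\E\Sigma$ by $O(\xi^6q)=O(\xi^{7/4})$ in norm. So it suffices to treat the perturbed model. Expanding the third moment gives
\begin{equation}\label{eq-sparse}
\|(k\zeta)_z\|_{L^3}\lesssim q^{1/3}+\xi^2q\lesssim q^{1/3}.
\end{equation}

\emph{Step 2: a Riccati equation.} For $t_0\le r\le t$ take couplings $\beta-r$ and field $\gamma(r)+\partial^TB(r-t_0)+\zeta$. Let $m$ be the magnetization and $h=Qm$. Choose the deterministic path $\gamma$ by solving $\gamma'=\E h$ backwards from $\gamma(t)=g$. In \eqref{eq-riccati} the field has drift $h$, whereas here it has drift $\E h$. Therefore
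\begin{equation}\label{eq-mean}
\tfrac d{dr}\E\Sigma=-\E[\Sigma Q\Sigma]-\E\,U(\cdot,\cdot,h-\E h).
\end{equation}
In Step 3 we show that the last term has norm $O(t^{-2+2c})$. Since $\E A^2\succeq(\E A)^2$, the top eigenvalue $\lambda$ of $\E A$ then satisfies $\lambda'\le-\lambda^2+Ct^{-2+2c}$. The function $(r-t_0)^{-1}+\sqrt C\,t^{-1+c}$ is a supersolution, and the first claim follows.

\emph{Step 3: the error term.} The matrix is symmetric, so it suffices to bound $\sum_z\Cov(U_z,h_z)$, where $U_z=U(x,w,\delta_z)$ for fixed $x$ and $\|w\|_\infty\le1$. Let $R=\xi^{1/(12d)}$, and let $h^0_z$ be the conditional expectation of $h_z$ given the Gaussian noise within distance $R$ of $z$. The derivatives of $h_z$ in the field are $O(k(z-\cdot))$, and $\sum_{|y|>R}k(y)^2\lesssim1/R$. So Gaussian concentration and \eqref{eq-sparse} give $\|h_z-h_z^0\|_{L^3}\lesssim\sqrt{t/R}+q^{1/3}$. By Lemma~\ref{lem-U}(a) and Minkowski's inequality,
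\begin{equation}\label{eq-err1}
\E|U(x,w,h-h^0)|\lesssim\xi^5\big(\sqrt{t/R}+\xi^{-17/12}\big).
\end{equation}
For $h^0$, the Gaussian covariance identity gives
\[
|\Cov(U_z,h^0_z)|\lesssim t\sum_{|y|\le R+1}\E\Big|\frac{\partial U_z}{\partial g_{z+y}}\Big| .
\]
As the field at $z+y$ varies, $U_z$ is a polynomial of degree at most three in the probability $p$ that $\sigma_{z+y}=1$, and the derivative in that field is $2p(1-p)\frac d{dp}$. The four values of $\zeta_{z+y}$ give four values of $p$ whose mutual distances are of order $p(1-p)$. By Lagrange interpolation, $|\partial U_z/\partial g_{z+y}|$ is at most a constant times the sum of $|U_z|$ over these four values. Hence, for each $y$,
\[
\sum_z\E\Big|\frac{\partial U_z}{\partial g_{z+y}}\Big|\lesssim\E\sum_z|U_z|+\frac1q\,\E\sum_z|U_z|\mathbf 1_{\{\zeta_{z+y}\ne0\}}\lesssim\xi^5+\xi^3q^{-2/3}.
\]
The last step uses Lemma~\ref{lem-U}(a), with the signs of the $U_z$ as test vector, and \eqref{eq-sparse}. So
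\begin{equation}\label{eq-err2}
\sum_z|\Cov(U_z,h_z^0)|\lesssim tR^d\xi^{6-1/6}=t\,\xi^{6-1/12}.
\end{equation}
For small $\eps$ and $c$, both \eqref{eq-err1} and \eqref{eq-err2} are $O(t^{-2+2c})$.
\end{proof}

Now let $\mu$ be as in Theorem~\ref{thm-lsi}, and let $A_t=\partial\Sigma_t\partial^T$.

\begin{lemma}\label{lem-flow}
Let $0<s\le\beta$, let $v_s$ be $\cF_s$-measurable, and let $\frac{d}{dt}v_t=A_tv_t$. Then $\E_\nu\|v_\beta\|^2\lesssim s^{-2}\,\E_\nu\|v_s\|^2$ for every $\nu$.
\end{lemma}

\begin{proof}
The function $f(t)=(\E_\nu\|v_t\|^2)^{1/2}$ is nondecreasing. Since $\|A_t\|\le C/t$, the propagator from $t$ to $t'$ has norm at most $(t'/t)^C$.

Let $t\ge2s$ be small, and put $t_0=\max(s,t^{1+\eps'})$ for a small $\eps'<\eps$. Given $\sigma$ and $\cF_{t_0}$, the field at time $r\in(t_0,2t]$ is a deterministic vector plus $\partial^T(B(r)-B(t_0))$. So Lemma~\ref{lem-noise} applies to $\bar A_r=\E[A_r\mid\sigma,\cF_{t_0}]$. Let $\bar v$ solve $\frac d{dr}\bar v=\bar A\bar v$ with $\bar v_{t_0}=v_{t_0}$. By Duhamel's formula, the $L^2$ norm of $v_r-\bar v_r$ is $O(t^{c-2C\eps'})f(t_0)$, which is $O(t^{c/2})f(t)$ for small $\eps'$. Also
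\[
\|\bar v_{2t}\|\le\frac{2t-t_0}{t-t_0}(1+Ct^c)\|\bar v_t\|.
\]
Hence $f(2t)\le2(1+Ct_0/t+Ct^{c/2})f(t)$. Along $t=2^js$ the error terms have a bounded sum. The doublings with $t<2s$ or with $t$ not small cost a constant factor in total.
\end{proof}

\begin{proposition}\label{prop-local}
For every $\nu$ and $0\le t\le\beta$,
\[
\E_\nu H_t\lesssim\xi_t^2I(\nu),\qquad\E_\nu\|u_t\|^2\lesssim\xi_t^4I(\nu).
\]
\end{proposition}

\begin{proof}
The log-Sobolev inequality for product measures gives
\[
H_\beta\lesssim\sum_x\mu_\beta\big((\nabla_x\sqrt\varphi)^2\big)\big/\mu_\beta(\varphi).
\]
Here $\mu_\beta(\varphi)$ is the likelihood ratio of the observations, and $c_x\ge c$. So $\E_\nu H_\beta\lesssim I(\nu)$, and $\E_\nu\|u_\beta\|^2\lesssim I(\nu)$ by \eqref{eq-transport}.

By \eqref{eq-du}, $\langle v_t,\partial u_t\rangle$ is a martingale. Taking $v_s=\partial u_s$ in Lemma~\ref{lem-flow} gives $\E_\nu\|\partial u_s\|^2\lesssim s^{-2}I(\nu)$. On $[0,L^{-2}]$ the propagator is bounded, since $\|A_t\|\lesssim L^2$. Thus $\E_\nu\|\partial u_s\|^2\lesssim\xi_s^4I(\nu)$ for all $s\le\beta$. The first claim now follows from \eqref{eq-decomp}, and the second from \eqref{eq-transport}.
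\end{proof}

The case $t=0$ is Theorem~\ref{thm-lsi}. The bound on $\tmix$ follows because every law has entropy $O(n)$.

\section{The slow modes}\label{sec-modes}

From now on $\mu$ is the free measure on $\Lambda_L$, with covariance matrix $G$. Let $b_i$ be orthonormal eigenvectors of $G$, with eigenvalues $\chi^{(1)}=\chi_L\ge\chi^{(2)}\ge\cdots$ and $b_1\ge0$. Fix a small $\theta>0$, and call the mode $i$ \emph{slow} if $\chi^{(i)}\ge\theta L^2$. Let $\Pi$ be the orthogonal projection on the slow modes, and let $Z$ be the vector with coordinates
\[
Z_i=b_i\cdot\sigma\big/\sqrt{\chi^{(i)}}\qquad(i\text{ slow}).
\]
Constants may now depend on $\theta$, unless we say otherwise.

\begin{lemma}\label{lem-modes}
There are $O(1)$ slow modes. Let $b$ be one of them, with eigenvalue $\chi$, extended by zero to $\Z^d$. Then $\|b\|_\infty\lesssim n^{-1/2}$, and $\|b(\cdot+y)-b\|\to0$ for each fixed $y$. Moreover, with $w_t=b/\chi+tQb$ and $N_t=\Sigma_tw_t-b$,
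\begin{equation}\label{eq-N}
\E_\mu\|N_t\|^2\lesssim\xi_t^{-1/5}\qquad(0\le t\le\beta).
\end{equation}
\end{lemma}

\begin{proof}
Since $G\le k_L$, the matrix $G^d$ has norm $O(L^{2d}n^{-1/2})$ from $\ell^2$ to $\ell^\infty$. So every unit vector in the range of $\Pi$ has sup norm $O(n^{-1/2})$. This gives $\Pi_{xx}\lesssim1/n$, and hence the rank of $\Pi$ is bounded.

By \eqref{eq-riccati}, $dN_t=-\Sigma_tQN_t\,dt+d\mathcal M_t\,w_t$, and $N_0=0$. As $\|w_t\|_\infty\lesssim\xi_t^{-2}n^{-1/2}$, Lemma~\ref{lem-U}(b) bounds the quadratic variation up to time $t$ by $C\int_0^t\xi_r^{1.8}dr\lesssim\xi_t^{-1/5}$. The drift does not increase $\langle N,QN\rangle$, so $\E_\mu\|\partial N_t\|^2\lesssim\xi_t^{-1/5}$. The integrated drift therefore has $L^2$ norm at most $C\int_0^t\xi_r^{1.9}dr\lesssim\xi_t^{-1/10}$. This proves \eqref{eq-N}.

Fix $s>0$. By \eqref{eq-N}, $\|b-s(\E_\mu\Sigma_s)Qb\|\lesssim s^{1/20}+o(1)$. As in Section~\ref{sub-local}, we may replace $\E_\mu\Sigma_s$ here by its infinite-volume version, at a cost of $o(1)$. That version is a convolution operator. By (S2) and the law of total variance, its Fourier transform lies between $0$ and $C\min(s^{-1},|p|^{-2})$. Hence
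\[
\|b(\cdot+y)-b\|\lesssim s^{1/20}+|y|\sqrt s+o(1),
\]
and $s$ is arbitrary.
\end{proof}

\subsection{The constant $D$}
Let $\psi^\tau_x=\sum_y\nabla_xP_\tau\sigma_y$. For a slow mode $b$ and fixed $\tau$, Lemma~\ref{lem-modes} gives
\begin{equation}\label{eq-grad}
\sum_x\|\nabla_xP_\tau(b\cdot\sigma)-b_x\psi_x^\tau\|_\infty^2\to0.
\end{equation}
So by \eqref{eq-local}, $\cE(P_\tau(b\cdot\sigma),P_{\tau'}(b\cdot\sigma))\to\mu^\infty(c_0\psi_0^\tau\psi_0^{\tau'})$. By reversibility the limit is a nonincreasing nonnegative function $D_{\tau+\tau'}$ of $\tau+\tau'$. It follows that $\psi_0^\tau$ is Cauchy in $L^2(\mu^\infty)$ as $\tau\to\infty$. Call its limit $\psi_0^\infty$. Since $\psi^0_0=1$, we may define
\[
D=\lim_{\tau\to\infty}D_\tau=\mu^\infty(c_0\psi_0^\infty)\le1,\qquad\lambda_i=D/\chi^{(i)}.
\]
The function $P_\tau(b_1\cdot\sigma)$ has variance at least $\chi_L-2\tau$ and Dirichlet form $D_{2\tau}+o(1)$. Therefore
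\begin{equation}\label{eq-gapupper}
\gap\le(D+o(1))/\chi_L .
\end{equation}
Theorem~\ref{thm-lsi} and (S3) now show that $D>0$ and $\gap\asymp\lambda_1\asymp L^{-2}$.

\subsection{The drift}
Fix $c>0$. Call a law $\nu$ \emph{regular} if $\sigma\sim\nu$ can be coupled with a configuration $\sigma'$, whose density with respect to $\mu$ is at most $(\log L)^{10}$, so that with probability at least $1-L^{-c}$,
\begin{equation}\label{eq-regular}
\big\|k_\xi|\sigma-\sigma'|\big\|_\infty\le\xi L^{-c}\qquad\text{for all }L^{1/3}\le\xi\le L.
\end{equation}
We always observe coupled configurations with the same noise $B$. The two posterior fields then differ by $tQ(\sigma-\sigma')$.

\begin{proposition}\label{prop-drift}
For every $\eps>0$ there is $\tau$ such that, for large $L$, every slow mode $i$ and every regular $\nu$ with $H(\nu)\le L^{d-4}$ satisfy
\[
|\nu(\cL P_\tau Z_i+\lambda_iZ_i)|\le\eps L^{-1}\sqrt{I(\nu)}.
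\]
\end{proposition}

\begin{proof}
Write $b=b_i$, $\chi=\chi^{(i)}$, $I=I(\nu)$, $F=P_\tau(b\cdot\sigma)$ and $R=-\cL F$. Fix a small $s$ and put $S=s\,\E_\nu\langle Qb,u_s\rangle$. We compare both $\nu(b\cdot\sigma)/\chi$ and $\nu(R)/D$ with $S$. By \eqref{eq-hamming}, $\nu$ can be coupled to $\mu$ with $O(n/L)$ expected disagreements, so \eqref{eq-local} applies.

\emph{Step 1: the linear statistic.} By \eqref{eq-du}, the drift of $\langle w_t,u_t\rangle$ is $-\langle N_t,Qu_t\rangle$. So Proposition~\ref{prop-local} gives
\[
\Big|S-\frac{\nu(b\cdot\sigma)}\chi\Big|\lesssim\sqrt I\,\Big(\frac1{s\chi}+\int_0^s\xi_t^2\big(\E_\nu\|N_t\|^2\big)^{1/2}dt\Big).
\]
We claim that $\E_\nu\|N_t\|^2\lesssim\xi_t^{-1/5}+L^{-c'}$ for some $c'>0$. Note that always $\|N_t\|_\infty\lesssim n^{-1/2}$. If $\xi_t\ge L^{1/3}$, use the coupling from regularity. On the event \eqref{eq-regular}, the two copies of $N_t$ differ by $O(L^{-c}n^{-1/2})$ in sup norm, by Lemma~\ref{lem-U}(a). If $\xi_t<L^{1/3}$, use the coupling from \eqref{eq-hamming}. By \eqref{eq-crude} the two copies differ by $O(n^{-1/2}\xi_t^2\|\sigma-\sigma'\|_1)$ in $\ell^1$, so their expected squared distance is $O(\xi_t^2/L)$. In both cases the claim follows from \eqref{eq-N}. Hence
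\begin{equation}\label{eq-step1}
|S-\nu(b\cdot\sigma)/\chi|\lesssim(s^{1/20}+o(1))\sqrt I.
\end{equation}

\emph{Step 2: the part of $R$ not seen by time $s$.} By \eqref{eq-du}, \eqref{eq-decomp} and Cauchy--Schwarz,
\[
|\nu(R)-\E_\nu\mu_s(R)|^2\le2\,\E_\nu H_s\int_s^\infty\E_\nu\|\partial\Cov_t(R,\sigma)\|^2dt .
\]
As in \eqref{eq-grad}, $\Cov_t(R,\sigma_x)$ equals $-b_x\sum_y\Cov_t(\cL P_\tau\sigma_y,\sigma_x)$, up to an error that is $o(1)$ in $\ell^2$. The integrand is at most $C_{s,\tau}e^{-ct}$, because for $t>\beta$ each entry carries the factor $\var_{\mu_t}\sigma_x$. So by \eqref{eq-local} and dominated convergence, replacing $\E_\nu$ by $\E_\mu$ changes the integral by $o(1)$. It is then at most $\var_\mu R\le1/\tau$, by \eqref{eq-decomp} and the spectral theorem. With Proposition~\ref{prop-local},
\begin{equation}\label{eq-step2}
|\nu(R)-\E_\nu\mu_s(R)|\lesssim\big((s\tau)^{-1/2}+o(1)\big)\sqrt I.
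\end{equation}

\emph{Step 3: the part that is seen.} Let $\Phi=\mu_s(\varphi)$. It is a function of $Y=Y(s)$ with gradient $\Phi\,\partial u_s$. Put $\tilde\varphi(\sigma)=\E[\Phi\mid\sigma]$. Then
\[
\E_\nu\mu_s(R)=\mu(R\tilde\varphi)=\cE(F,\tilde\varphi).
\]
Replacing $\sigma_x$ by $a\in[-1,1]$ multiplies the density of $Y$ by
\[
\exp\sum_{e\ni x}\Big((a-\sigma_x)\big(Y_e-s(\partial\sigma)_e\big)-\tfrac s2(a-\sigma_x)^2\Big).
\]
Let $\rho_x$ be the average of this factor over $a\in[-1,1]$. Integrating the derivative in $a$ gives $\nabla_x\tilde\varphi=s\,\E[\Phi\,(Qu_s)_x\,\rho_x\mid\sigma]$. Therefore
\[
\E_\nu\mu_s(R)=s\,\E_\nu\langle\Theta,Qu_s\rangle,\qquad\Theta_x=\mu_s(c_x\rho_x\nabla_xF).
\]
By Proposition~\ref{prop-local}, \eqref{eq-grad} and \eqref{eq-local},
\begin{equation}\label{eq-step3}
|\E_\nu\mu_s(R)-DS|\lesssim\sqrt I\,\big(\E_\nu\|\Theta-Db\|^2\big)^{1/2}=(\Delta+o(1))\sqrt I,
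\end{equation}
where $\Delta=\|\mu_s^\infty(c_0\rho_0\psi_0^\tau)-D\|_{L^2}$. Since $\E[(\rho_0-1)^2\mid\sigma]\lesssim s$,
\[
\Delta\le C\sqrt s+\|\psi_0^\tau-\psi_0^\infty\|_{L^2}+\|\mu_s^\infty(c_0\psi_0^\infty)-D\|_{L^2}.
\]
The last term tends to $0$ with $s$. Indeed, for local $f$, \eqref{eq-decomp} gives $\var(\mu_s(f))\le C_fs\|k_L\|^2\le C_f's$, uniformly in the volume, and local functions are dense in $L^2(\mu^\infty)$.

Now choose $s$ small and then $\tau$ large. Combine \eqref{eq-step1}, \eqref{eq-step2} and \eqref{eq-step3}, and divide by $\sqrt\chi$.
\end{proof}

The corrector changes $Z_i$ very little: for every $\nu$,
\begin{equation}\label{eq-corrector}
|\nu(P_\tau Z_i-Z_i)|\le C_\tau L^{-1}\sqrt{H(\nu)}.
\end{equation}
To see this, write $X=P_\tau Z_i-Z_i=\cL f$ with $f=\int_0^\tau P_rZ_i\,dr$. Both $\nabla_xf$ and $\nabla_xX$ are at most $C_\tau/(L\sqrt n)$ in absolute value. So for real $a$,
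\[
|\mu(Xe^{aX})|=|\cE(f,e^{aX})|\le C_\tau|a|L^{-2}\mu(e^{aX}).
\]
Thus $X$ is subgaussian with variance proxy $C_\tau L^{-2}$, which gives \eqref{eq-corrector}.

\subsection{The entropy}
\begin{proposition}\label{prop-entropy}
For every $\delta>0$ there are $\theta>0$ and $C_0$ such that, for large $L$, every regular $\nu$ with density at most $e^M$ satisfies
\[
H(\nu)\le\delta L^2I(\nu)+C_0\big(\nu(\|Z\|^2)+1+L^{-c}M\big).
\]
\end{proposition}

\begin{proof}
In this proof $C$ and $\lesssim$ depend only on $d$. Let $s=K/L^2$ with $K$ large, and then take $\theta$ small in terms of $K$. Write $\Pi^\perp=1-\Pi$, and let $\cB$ be the event that $\|\Sigma_t\Pi^\perp\|>C\sqrt\theta L^2$ for some $t\le s$.

Under $\E_\mu$, \eqref{eq-riccati} gives $\Sigma_t\preceq G+\mathcal M_t$. By Lemma~\ref{lem-U}(c), the matrix quadratic variation of $\mathcal M$ up to time $s$ has norm $O(KL^{3.8})$. By the matrix Freedman inequality \cite{T}, $\sup_{t\le s}\|\mathcal M_t\|\le L^{1.95}$ except with stretched-exponentially small probability. In that case
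\[
\|\Sigma_t\Pi^\perp\|^2\le\|\Sigma_t\|\,\|\Pi^\perp\Sigma_t\Pi^\perp\|\lesssim\theta L^4 .
\]
By regularity and Lemma~\ref{lem-U}(a), $\cB$ has probability at most $2L^{-c}$ under $\E_\nu$.

We have $\|u_t\|^2\lesssim L^2H_t\le L^2(M-\log\mu_t(\varphi))$, and $\E_\nu(-\log\mu_t(\varphi))_+\le1$. Therefore
\[
\E_\nu[\|u_t\|^2;\cB]\lesssim\Gamma^2,\qquad\text{where }\Gamma^2=L^2\big(\nu(\|Z\|^2)+1+L^{-c}M\big).
\]

Below, $\|\cdot\|_{L^2}$ refers to $\E_\nu$, and $C'$ may depend on $K$ and $\theta$. Let $V_r$ be the propagator of $\dot w=Q\Sigma w$ from time $r$ to time $s$. By \eqref{eq-du}, $u_t=\E_\nu[V_t^Tu_s\mid\cF_t]$. Also $\|V_r\|\le e^{CK}$ and $V_t=1+\int_t^sV_rQ\Sigma_r\,dr$. So $\|V_t\Pi^\perp\|\le2$ off $\cB$, for small $\theta$. By Proposition~\ref{prop-local},
\[
\sup_{t\le s}\|\Pi^\perp u_t\|_{L^2}\le C\sqrt{I(\nu)}/s+C'\Gamma .
\]

Next, $\Pi u_t=\Pi\nu_t(\sigma)-\Pi m_t$, and the first term has $L^2$ norm at most $C\Gamma$. The second is $\int_0^t\Pi\Sigma_rQu_r\,dr$ plus a martingale of $L^2$ norm at most $C'L$, because $\Pi$ has bounded rank. By Lemma~\ref{lem-modes}, $\|Qb_i-4d\,b_i\|\to0$, so $\|\Pi Q\Pi^\perp\|\to0$. Hence $\|\Sigma_rQ\Pi^\perp\|\lesssim\sqrt\theta L^2$ off $\cB$, and
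\[
\|\Pi u_t\|_{L^2}\le C'\Gamma+CK\sqrt\theta\,\sup_{r\le s}\|\Pi^\perp u_r\|_{L^2}+CL^2\int_0^t\|\Pi u_r\|_{L^2}\,dr .
\]
For small $\theta$, Gronwall's inequality gives $\sup_{t\le s}\|u_t\|_{L^2}\le C\sqrt{I(\nu)}/s+C'\Gamma$. By \eqref{eq-decomp} and Proposition~\ref{prop-local},
\[
H(\nu)\le CI(\nu)/s+C's\,\Gamma^2 .
\]
It remains to take $K\ge C/\delta$.
\end{proof}

\section{Cutoff}\label{sec-cutoff}

In this section $\sigma(t)$ denotes the Glauber dynamics. Fix a small $\eta>0$, and put
\[
z_*=L^{(d-4)/2-\eta/2},\qquad z_0=L^{(d-4)/2-2\eta}.
\]
Let $\mu^h$ be the Ising measure with field $h=z_0b_1/\sqrt{\chi_L}\ge0$. Its density is proportional to $e^{z_0Z_1}$, and $\|k_Lh\|_\infty\lesssim L^{-1-2\eta}$.

\subsection{Entering the linear regime}
\begin{lemma}\label{lem-burn}
There are $C_*$, independent of $\eta$, and $c=c(\eta)>0$ with the following property. Let $\sigma$ be the state of the chain either at a time $t\ge C_*\eta L^2\log L$ from any initial state, or at any time from $\mu^h$. Then $\sigma$ can be coupled with $\sigma'\sim\mu$ so that, with probability at least $1-L^{-c}$, both \eqref{eq-regular} and $\|Z(\sigma)\|\le z_*$ hold.
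\end{lemma}

We call the laws in this lemma \emph{reference laws}.

\begin{proof}
Let $\eta'=\eta/(4d)$ and $\ell=L^{1-\eta'}$. For a vector $f$, put
\[
a_R(f)=\max_xR^{-d}\sum_{|y-x|\le R}f_y .
\]
Let $\sigma^+$ be the chain started from all-plus.

\emph{Step 1: block averages.} On a ball of radius $R\le\ell$, the chain $\sigma^+$ is dominated by the chain in which all sites of $\Lambda_L$ outside the concentric box of side $6\ell$ are frozen at plus. By Theorem~\ref{thm-lsi}, after time $C\ell^2\log L$ the latter is within $L^{-10d}$ of its equilibrium. In that equilibrium the spins of the ball have mean $O(1/\ell)$, by (S4) and Griffiths' inequality. Their sum is subgaussian with variance proxy $O(R^{d+2})$. So at any later time, with probability $1-O(L^{-5d})$,
\begin{equation}\label{eq-blocks}
a_R(\sigma^+)\lesssim1/\ell+R^{-3/2}\log L\qquad\text{for all }R\le\ell .
\end{equation}
The same bound holds for $\pm\sigma'$ when $\sigma'\sim\mu$.

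\emph{Step 2: entropy.} Let $\nu$ be the law of $\sigma^+$ at such a time. By reversibility and monotonicity its density is increasing, so $u_t\ge0$ by FKG. Couple $\sigma^+\ge\sigma'\sim\mu$. The mean $m_t$ is increasing in the observations, so it is at least the posterior mean of $\sigma'$ given the observations of $\sigma'$. Hence \eqref{eq-blocks} and Jensen's inequality give $\E_\nu a_\ell(u_t)^2\lesssim\ell^{-2}$. Splitting $k_L$ at distance $\ell$ in \eqref{eq-transport},
\[
\|u_t\|^4\lesssim H_t\big(\ell^2\|u_t\|^2+L^2n\,a_\ell(u_t)^2\big).
\]
Thus, with $H=H(\nu)$, we have $\E_\nu\|u_t\|^2\lesssim\ell^2H+(L/\ell)\sqrt{nH}$. Use this in \eqref{eq-decomp} up to time $s=L^{\eta'-2}$, and Proposition~\ref{prop-local} at time $s$. Since $s\ell^2\to0$, we obtain
\[
H\lesssim L^{2-\eta'}I(\nu)+L^{d-4+4\eta'} .
\]
As $\frac d{dt}H\le-4I$, the entropy is $O(L^{d-4+4\eta'})$ by time $L^2$. By Theorem~\ref{thm-lsi} it is at most $L^{d-4-4\eta}$ after time $C_*\eta L^2\log L$. Then \eqref{eq-hamming} gives $\E\sum_x\sigma_x^+\lesssim nL^{-1-2\eta}$.

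\emph{Step 3: the coupling.} The monotone coupling places $\sigma$ and a stationary chain $\sigma'$ between $\sigma^+$ and the chain $\sigma^-$ started from all-minus. Let $f=\sigma^+-\sigma^-\ge|\sigma-\sigma'|$. By symmetry $f$ satisfies \eqref{eq-blocks}. By Markov's inequality, $\|f\|_1\le nL^{-1-\eta}$ with probability $1-O(L^{-\eta})$. For the chain started from $\mu^h$, take instead $f=\sigma^h-\sigma'$, where $\sigma^h$ is the stationary chain in the field $h$. Its spins have mean at most $\|k_Lh\|_\infty$, so $f$ satisfies the same two bounds.

Now $\|k_\xi f\|_\infty\lesssim\sum_RR^2e^{-cR/\xi}a_R(f)$, summed over dyadic $R$. By \eqref{eq-blocks}, the terms with $R\le L^{1-2\eta'}$ contribute $O(\xi L^{-\eta'}+\sqrt\xi\log L)$. For the others use $a_R(f)\le(L/R)^dL^{-1-\eta}$; they contribute $O(\xi L^{-\eta/2})$. This gives \eqref{eq-regular}. Finally,
\[
\|Z(\sigma)-Z(\sigma')\|\lesssim\|f\|_1/(L\sqrt n)=o(z_*),
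\]
and $Z(\sigma')$ has bounded variance.
\end{proof}

\subsection{One period}
Let $T=L^2$, and let $E_t$ be the diagonal matrix with entries $e^{-\lambda_it}$. Call a law \emph{admissible} if it is at most $(\log L)^4$ times a reference law.

\begin{proposition}\label{prop-period}
For every $\delta>0$ there are $\theta>0$ and $C_1\geq 1$ such that the following holds for each $\eps>0$ and large $L$. Start the chain from an admissible law with density at most $e^M$, where $M\ge L^\eta$.
\begin{itemize}
\item[(a)] If $2M\le L^{d-4}$, then for each $t\le T$,
\[
\P\big(\|Z(\sigma(t))-E_tZ(\sigma(0))\|>\eps\sqrt M\big)\le(\log L)^{-4}.
\]
\item[(b)] If $\P(\|Z(\sigma(t))\|>z)\le(\log L)^{-4}$ for each $t\le T$, then the density $\varphi_T$ of $\sigma(T)$ satisfies
\[
\P\big(\log\varphi_T(\sigma(T))>\delta M+C_1z^2\big)\le(\log L)^{-3}.
\]
\end{itemize}
\end{proposition}

\begin{proof}
Let $\P'$ be the law of the path conditioned on an event of probability at least $(\log L)^{-5}$, and let $\nu_t'$ be its marginals. These are at most $(\log L)^9$ times a reference law. Reweighting the coupling of Lemma~\ref{lem-burn} shows that they are regular, with a smaller $c$. Their densities are at most $e^{2M}$, and $\int_0^TI(\nu'_t)\,dt\le2M$ by \eqref{eq-dv}.

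(a) Fix $i$, and let $F=P_\tau Z_i$, with $\tau$ from Proposition~\ref{prop-drift} for a small $\eps'$. The process
\[
e^{\lambda_it}F(\sigma(t))-F(\sigma(0))-\int_0^te^{\lambda_ir}(\cL F+\lambda_iF)(\sigma(r))\,dr
\]
is a $\P$-martingale. Its variance up to time $T$ is at most $C_\tau$, since $\sum_x(\nabla_xF)^2\le C_\tau L^{-2}$. So its mean under $\P'$ is $o(\sqrt M)$. Proposition~\ref{prop-drift}, \eqref{eq-corrector} and Cauchy--Schwarz in time now give
\[
\big|\E'\big[Z_i(\sigma(t))-e^{-\lambda_it}Z_i(\sigma(0))\big]\big|\le(C\eps'+o(1))\sqrt M .
\]
Hence the event that this difference exceeds $2C\eps'\sqrt M$ has probability less than $(\log L)^{-5}$, since otherwise we could condition on it. The same holds with the opposite sign. A union bound over the slow modes proves (a).

(b) Take $\theta$ and $C_0$ from Proposition~\ref{prop-entropy}, applied with $\delta/4$. Suppose that the event in (b) has probability more than $(\log L)^{-3}$, and condition on it. Then
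\[
H(\nu_T')\ge\nu'_T(\log\varphi_T)\ge\delta M+C_1z^2 .
\]
By the chain rule for entropy, $H(\nu_T')\le H(\nu_t')+H(\P'|\P)$ for all $t\le T$, and the last term is at most $3\log\log L$.

Next, $\nu_t'(\|Z\|>z)\le1/\log L$. Since $Z$ is subgaussian under $\mu$ and $\nu'_t$ has density at most $e^{2M}$, values $\|Z\|^2>CM$ contribute $o(1)$ to $\nu_t'(\|Z\|^2)$. Thus $\nu_t'(\|Z\|^2)\le z^2+o(M)$. At some $t\le T$ we have $L^2I(\nu_t')\le2M$, and there Proposition~\ref{prop-entropy} gives
\[
H(\nu_t')\le\delta M/2+C_0z^2+o(M).
\]
This is a contradiction if $C_1\ge C_0$.
\end{proof}

We now fix the constants. Let $\kappa_i=e^{-\lambda_iT}$. Since $\lambda_1T\asymp1$, there is a constant $\kappa_0>0$ with $\kappa_1\ge2\kappa_0$. Take $\delta=\min(\kappa_0^2/128,e^{-2d/\eta})$, and then $\theta$ and $C_1$ from Proposition~\ref{prop-period}. Put $C_2=256C_1/\kappa_0^2$. Applying the proposition with $M=2C_2z^2$, and with $2z$ in part (b), gives the following for each fixed $\eps>0$.

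\begin{itemize}
\item[($*$)] Let $L^\eta\le z\le2z_*$. Start from an admissible law supported on $\{\|Z\|\le z\}$, with density at most $e^{2C_2z^2}$. Then with probability at least $1-2(\log L)^{-3}$,
\[
\|Z(\sigma(T))-E_TZ(\sigma(0))\|\le\eps z,\qquad\log\varphi_T(\sigma(T))\le C_2\kappa_0^2z^2/32 .
\]
\end{itemize}

In both bounds below we run $O(\log L)$ periods and discard the exceptional paths after each. The surviving sub-probability measure is dominated by a reference law. The total discarded mass is $o(1)$, so in particular the surviving mass always exceeds $\frac12$.

\subsection{Upper bound on the mixing time}
Start from any state and wait for time $C_*\eta L^2\log L$. The density is then at most $e^{M}$ with $M=O(n)$. By Lemma~\ref{lem-burn}, Proposition~\ref{prop-period}(b) applies with $z=z_*$. Each period therefore replaces $M$ by $\delta(M+1)+C_1z_*^2$. By the choice of $\delta$, after $\lceil\eta\log L\rceil$ periods the surviving measure has density at most $e^{C_2z_*^2}$. Discard also the set $\{\|Z\|>z_*\}$.

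Suppose that the surviving measure is supported on $\{\|Z\|\le z\}$ and has density at most $e^{C_2z^2}$. By ($*$) with $\eps=\eta\kappa_0$, the same holds one period later with $z$ replaced by $(1+\eta)\kappa_1z$. So $z$ falls from $z_*$ to below $L^\eta$ in time $(\frac{d-4}2+O(\eta))\lambda_1^{-1}\log L$. The normalized surviving measure then has entropy $O(L^{2\eta})$. By Theorem~\ref{thm-lsi}, a further time $O(\eta L^2\log L)$ makes its entropy $o(1)$. Since $\eta$ is arbitrary, for every fixed $0<\eps<1$,
\begin{equation}\label{eq-upper}
\tmix(\eps)\le\Big(\frac{d-4}2+o(1)\Big)\lambda_1^{-1}\log L .
\end{equation}

\subsection{Lower bound on the mixing time}
We must keep $Z$ from drifting into faster modes. There are boundedly many slow modes, so we can choose $\kappa\in[(1-\eta)\kappa_1,\kappa_1]$ with $|\kappa^2-\kappa_i^2|\ge c'$ for all $i$, where $c'>0$ does not depend on $L$. Let
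\[
\Psi(Z)=\|E_TZ\|^2-\kappa^2\|Z\|^2 .
\]
Then
\[
\Psi(E_TZ)-\kappa^2\Psi(Z)=\sum_i(\kappa_i^2-\kappa^2)^2Z_i^2\ge c'^2\|Z\|^2 .
\]
So we can fix $\eps>0$ such that, whenever $\Psi(Z)\ge0$ and $\|Z'-E_TZ\|\le2\eps\|Z\|$,
\begin{equation}\label{eq-cone}
\Psi(Z')\ge0\qquad\text{and}\qquad\|Z'\|\ge(1-2\eta)\kappa_1\|Z\|.
\end{equation}

Start from $\mu^h$, and let $z_j=\frac12z_0((1-2\eta)\kappa_1)^j$ for $j\ge1$. We claim that, as long as $z_j\ge L^\eta$, the surviving measure at time $jT$ is supported on $\{\Psi(Z)\ge0,\ \|Z\|\ge z_j\}$ and has density at most $e^{C_2\|Z\|^2}$.

By Lemma~\ref{lem-U}(a), the covariance matrix in the field $rh$, for $0\le r\le1$, is within $O(L^{2-2\eta})$ of $G$. So under $\mu^h$ the vector $Z$ has mean $z_0(1,0,\dots,0)+o(z_0)$ and bounded variance. The density of $\mu^h$ is at most $e^{z_0\|Z\|}$. After discarding mass $o(1)$, the claimed properties therefore hold at time $0$, with $\|Z\|\ge z_0/2$.

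For the inductive step, discard $\{\|Z\|>z_*\}$ and split the rest into $O(\log L)$ dyadic shells $\{z/2<\|Z\|\le z\}$. Discard the shells of mass less than $(\log L)^{-3}$. Each remaining shell, once normalized, satisfies the hypotheses of ($*$). By \eqref{eq-cone}, its surviving paths end at a value $Z'$ with $\Psi(Z')\ge0$ and $\|Z'\|\ge\max(z_{j+1},\kappa_0z/4)$. Their density is at most $e^{C_2\kappa_0^2z^2/32}\le e^{C_2\|Z'\|^2/2}$. Summing over the shells proves the claim. The mass lost in one period is $O((\log L)^{-2})$.

So at time $(\frac{d-4}2-O(\eta))\lambda_1^{-1}\log L$ we still have $\|Z\|\ge L^\eta$ with probability $1-o(1)$. Under $\mu$ this event has probability $o(1)$. This gives the lower bound matching \eqref{eq-upper}.

\subsection{The spectral gap}
In view of \eqref{eq-gapupper}, it remains to show that $\lambda=\gap$ is at least $(1-o(1))\lambda_1$. Let $f$ be an increasing eigenfunction for $\lambda$ with variance one, which exists by \cite{N}. Theorem~\ref{thm-lsi} and hypercontractivity \cite{DS} give $\mu(f^4)\lesssim1$. We first show that $f$ is correlated with a slow mode.

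Let $u_t=\Cov_t(f,\sigma)\ge0$ and $V_t^2=\var_{\mu_t}f$. Linearizing Proposition~\ref{prop-local} around $\nu=\mu$ gives $\E_\mu V_s^2\le\frac12$ for $s=C/L^2$, with $C$ large. So by \eqref{eq-decomp}, $\E_\mu\|u_t\|^2\gtrsim L^2$ for some $t\le s$. By Cauchy--Schwarz, $\|u_t\|^4\le V_t^2\langle u_t,k_Lu_t\rangle$. Splitting $k_L$ at distance $R$ gives
\[
\|u_t\|^2\lesssim R^2V_t^2+R^{1-d/2}V_t\|u_t\|_1 .
\]
Take $R$ to be a small multiple of $L$, and put $X=\|u_t\|_1/(L\sqrt n)$. Then $\E_\mu[V_tX]\gtrsim1$. Also $X\lesssim V_t$, because $\|u_t\|_1=\Cov_t(f,\sum_x\sigma_x)$. Hence
\[
1\lesssim(\E_\mu[V_tX])^2\lesssim\E_\mu X\cdot\E_\mu V_t^3\lesssim\E_\mu X .
\]
The entries of $u_t$ have nonpositive drift, so $\Cov_\mu(f,\sum_x\sigma_x)\ge cL\sqrt n$, with $c$ independent of $\theta$. The modes that are not slow contribute at most $\sqrt\theta L\sqrt n$ to this covariance. So for small $\theta$, some slow mode has $|\mu(fZ_i)|\gtrsim1$.

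For small $a$ the law $(1+af)\mu$ is regular. Applying Proposition~\ref{prop-drift} to it and letting $a\to0$, we get
\[
|\lambda_i-\lambda e^{-\lambda\tau}|\,|\mu(fZ_i)|\le\eps L^{-1}\sqrt\lambda .
\]
As $\lambda\asymp L^{-2}$ and $\eps$ is arbitrary, $\lambda\ge\lambda_1-o(L^{-2})$. This completes the proof of Theorem~\ref{thm-cutoff}. \qed

\section{Concluding remarks and open problems}\label{sec-open}

\begin{itemize}
\item Our method does not reach $d=3,4$, and we prove nothing about critical slowdown there. In $d=4$ the power saving in Lemma~\ref{lem-U}(b) disappears, as does the constant $\frac{d-4}2$.
\item The proof bounds the cutoff window only by $o(L^2\log L)$. A rate for the convergence $D_\tau\to D$ would be the first step towards a sharper bound.
\begin{question}
Is the window of order $L^2$, with the profile of a one-dimensional Ornstein--Uhlenbeck process?
\end{question}
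\item We expect Theorem~\ref{thm-cutoff} to hold under the plus boundary condition as well. On the torus we expect no cutoff, since there the total magnetization should behave as on the complete graph.
\item On the critical tree, $\tmix\gg\gap^{-1}$ by \cite{DLP}.
\begin{question}
Does the critical Ising model on a regular tree with free boundary exhibit cutoff?
\end{question}
\end{itemize}

\end{document}
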